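\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Proj}{{\mathbb P}}
\newcommand{\mB}{{\mathcal B}}
\newcommand{\mE}{{\mathcal E}}
\newcommand{\mF}{{\mathcal F}}
\newcommand{\mO}{{\mathcal O}}
\newcommand{\mU}{{\mathcal U}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\iu}{\sqrt{-1}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\re}{\operatorname{Re}}
\def\corr#1{\left\langle{#1}\right\rangle}

\begin{document}

\title{Divergence of the genus expansion of Gromov-Witten potentials}
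\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least two whose quantum cohomology is convergent and generically semisimple, for example an algebraic GKM manifold. We prove that its primary genus-$g$ potential grows exactly like $(2g)!$, up to exponential factors. In particular the sum over all genera diverges almost everywhere. We also prove that the analytic continuation of the potentials always meets a hypersurface along which every genus is governed by the Painlev\'e I equation.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety of dimension $s$, and let $H$ be its even cohomology with complex coefficients. The \emph{primary genus-$g$ potential} of $X$ is
\[
\mF_g(\tau)=\sum_{n\ge0}\sum_{d}\frac1{n!}\corr{\tau,\dots,\tau}_{g,n,d},\qquad \tau\in H,
\]
where $d$ runs over $H_2(X,\Z)/\text{torsion}$. Suppose that the big quantum cohomology of $X$ is generically semisimple. Then all the cohomology of $X$ is of type $(p,p)$ \cite{HMT}. We can therefore choose a homogeneous basis $\gamma_1,\dots,\gamma_N$ of $H$ whose members $\gamma_1,\dots,\gamma_r$ of degree two are ample integral classes. Write $\tau=\sum\tau^a\gamma_a$ and $|d|=\sum_{a\le r}\langle\gamma_a,d\rangle$. The quantum product and the $\mF_g$ with $g\ge2$ are power series in
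\[
e^{\tau^1},\dots,e^{\tau^r},\tau^{r+1},\dots,\tau^N .
\]
If the quantum product converges, then by a theorem of Coates and Iritani \cite{CI} all these series converge on one polydisc $\Delta$ around the origin.

Iritani \cite{Iritani:conv} and Milanov \cite{Milanov} have recently established the convergence of the quantum product for \emph{algebraic GKM manifolds}, that is, for smooth projective varieties on which a torus acts with finitely many fixed points and finitely many one-dimensional orbits. Iritani also treats every fixed genus. This leaves the question of what happens to the sum over all genera, $\sum_g\epsilon^{2g-2}\mF_g$. String theory predicts growth of order $(2g)!$ \cite{Shenker}. The difficulty is the lower bound, since Gromov-Witten invariants have no definite sign and all the contributions to $\mF_g$ can cancel, as they do for $\Proj^1$. In this paper we show that the prediction holds in every dimension $s\ge2$. Put
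\[
a_g=\frac{1}{(3g-3)!}\int_{\overline M_{g,3g-3}}\psi_1^2\cdots\psi_{3g-3}^2\qquad(g\ge2).
\]

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety of dimension $s\ge2$. Assume that its big quantum cohomology is generically semisimple and convergent; this holds for every algebraic GKM manifold. Then we have the following.
\begin{itemize}
\item[(1)] For every nonempty relatively compact open set $B\subset\Delta$ there are $c,C>0$ such that
\[
c^g(2g)!\le\sup_B|\mF_g|\le C^g(2g)!\qquad\text{for all } g\ge2.
\]
\item[(2)] At every point of $\Delta$ outside a pluripolar set, in particular almost everywhere,
\[
0<\limsup_{g\to\infty}\left(\frac{|\mF_g|}{(2g)!}\right)^{1/g}<\infty .
\]
At such a point $\sum_g\epsilon^{2g-2}\mF_g$ diverges for every $\epsilon\ne0$.
\item[(3)] There are a germ of a smooth hypersurface $\{\varrho=0\}\subset H$ and a path from $\Delta$ to it, along which all the $\mF_g$ continue analytically, such that
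\[
\mF_g=a_g\,\varrho^{5(1-g)/2}\bigl(1+O(\varrho^{1/2})\bigr)\qquad\text{for all } g\ge2 .
\]
The structure constants of the quantum product are unbounded there. In particular, neither $\mF_0$ nor any $\mF_g$ with $g\ge2$ is entire.
\item[(4)] There are $c,C>0$ such that every genus $g\ge2$ has a primary invariant with
\[
n+|d|\le Cg,\qquad \left|\corr{\gamma_{a_1},\dots,\gamma_{a_n}}_{g,n,d}\right|\ge c^g\,(2g)!\,n! .
\]
\end{itemize}
\end{theorem}

One might hope to repair the divergence by Borel summation in a fixed direction over the whole polydisc. Outside dimension three, this is impossible.

\begin{corollary}\label{cor:borel}
Let $X$ be as in Theorem \ref{thm:main}, with $s\ne3$. For every $\theta\in\R$ there is a point of $\Delta$ at which the Borel transform $\sum_{g\ge2}\mF_g\,\zeta^{2g}/(2g)!$ cannot be continued along the whole ray $\arg\zeta=\theta$.
\end{corollary}

We deduce Theorem \ref{thm:main} from a criterion for Frobenius manifolds. A semisimple point is \emph{tame} if its canonical coordinates are pairwise distinct. A Stokes matrix $S$ is \emph{indecomposable} if the graph with an edge for each nonzero $S_{ij}$, $i<j$, is connected.

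\begin{theorem}\label{thm:frob}
Let $M$ be a small neighbourhood of a tame semisimple point of a Frobenius manifold with Euler field, and let $\mF_g$ be its Givental potentials. Assume that the grading operator has real eigenvalues, that the Stokes matrix $S$ is indecomposable, and that $S+S^T$ is not a real positive semidefinite matrix. Then parts {\rm(1)--(3)} of Theorem \ref{thm:main} hold with $M$ in place of $\Delta$.
\end{theorem}

The proof takes place far from the large radius limit. Mutations produce a Stokes multiplier outside $[-2,2]$. We let the two corresponding canonical coordinates approach each other along a logarithmic spiral, and show that the length of one idempotent then acquires a simple zero. At such a zero a single term dominates Givental's formula, so no cancellation can occur. Plurisubharmonicity carries the resulting lower bound back to every open set.

\begin{remark}
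(1) The upper bound is essentially known: Borot, Eynard and Giacchetto \cite{BEG} proved it for topological recursion. We include a proof because we need uniformity near the poles. The lower bounds known to me rest on positivity or on closed formulas. Examples are the descendants of a point \cite{IZ}, Weil-Petersson volumes \cite{ST}, and constant maps to threefolds \cite{FP}.

(2) It is well known that a degenerate branch point of the kind used here leads to Painlev\'e I; see \cite{IZ,EO}. For $\Proj^2$ such behaviour was predicted by Di Francesco and Itzykson \cite{DFI}, and Guo, Tian and Xu \cite{GTX} obtained the large-degree asymptotics in all genera. The new point here is that such a singularity exists for every $X$ in Theorem \ref{thm:main}. We do not claim that it lies on the boundary of the domain of convergence.

(3) The analysis of colliding singularities follows the approach of Jimbo \cite{Jimbo}, and spiral paths were used for three-dimensional Frobenius manifolds by Guzzetti \cite{Guzzetti}. Since our monodromy data are fixed and may be resonant, we cannot impose genericity conditions on them. Lemmas \ref{lem:trivial} and \ref{lem:unit} replace such conditions. For Lemma \ref{lem:mutation}, compare the rank three results of Dubrovin and Mazzocco \cite{DM}.

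(4) The hypothesis $s\ge2$ is necessary, since $\mF_g=0$ for $g\ge2$ when $X$ is a point or $\Proj^1$. The exceptional set in part (2) can be nonempty: for $\Proj^2$, these $\mF_g$ vanish on $H^2(X)$. We make no claim in the non-semisimple case, and we do not compute the limit superior in part (2).
\end{remark}

\section{Estimates for sums over stable graphs}\label{sec:graphs}
In this section we show that Theorem \ref{thm:frob} follows from the existence of one special point in the analytic continuation of $M$.

\subsection{Givental's formula}
We use the standard theory of \cite{Dubrovin}. Let $H$ be the space of flat vector fields on $M$, with flat coordinates $\tau^a$, unit $\one$, Euler field $E$ and grading operator $\mu$. The Dubrovin connection is
\[
\nabla=d-\frac1z\sum_a(\gamma_a\star)\,d\tau^a+\Bigl(\frac1z\,E\star{}+\mu\Bigr)\frac{dz}z .
\]
Let $u_1,\dots,u_N$ be the eigenvalues of $E\star$, and put $\partial_i=\partial/\partial u_i$. Write $\partial_i=h_if_i$, where $\Psi=(f_1,\dots,f_N)$ is an orthonormal frame. In this frame the unit is the vector $h=(h_1,\dots,h_N)^T$, the operator $E\star$ is $U=\diag(u_i)$, and $\mu$ is a skew-symmetric matrix $V$.

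There is a formal flat frame $\Psi R(z)e^{U/z}$ with $R(z)=1+R_1z+\cdots$. It satisfies $R(-z)^TR(z)=1$ and
\begin{equation}\label{eq:R}
[R_{k+1},U]=(k+V)R_k .
\end{equation}
Flatness of the unit gives
\begin{equation}\label{eq:dh}
\partial_jh_i=(R_1)_{ij}h_j=\frac{V_{ij}}{u_j-u_i}\,h_j\quad(i\ne j),\qquad \sum_j\partial_jh_i=0 .
\end{equation}

By the theory of isomonodromic deformations \cite{Malgrange,Dubrovin}, $\Psi$ and $V$ extend holomorphically to the complement $\mU$ of a hypersurface in the universal cover of $\{u\in\C^N: u_i\ne u_j\}$. We recall the construction in \S\ref{subsec:RH}. The manifold $\mU$ is connected, and $h$ and all the $R_k$ are holomorphic on it. The $h_i$ have no zeros on $M$, but they may have zeros on $\mU$.

Define vectors $T_l$ and matrices $W_{kl}$ by
\[
\sum_{l\ge2}T_lz^l=z\bigl(1-R(z)^{-1}\bigr)h,\qquad
\sum_{k,l\ge0}W_{kl}z^kw^l=\frac{1-R(z)^{-1}(R(w)^{-1})^T}{z+w}.
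\]
For $g\ge2$, Givental's formula \cite{Givental}, in the conventions of \cite{PPZ}, is
\begin{multline}\label{eq:givental}
\mF_g=\sum_{\Gamma}\frac1{\sharp\Aut(\Gamma)}\sum_{i,k}\ \prod_{\text{edges }\{f,f'\}}W^{i(f)i(f')}_{k(f)k(f')}\\
\times\prod_{v}\ \sum_{m\ge0}\frac{h_{i(v)}^{-\chi(v)-m}}{m!}\sum_{l_1,\dots,l_m\ge2}T^{i(v)}_{l_1}\cdots T^{i(v)}_{l_m}
\Bigl\langle\prod_{f\text{ at }v}\tau_{k(f)}\prod_{j=1}^m\tau_{l_j}\Bigr\rangle_{g(v)} .
\end{multline}
Here $\Gamma$ is a connected stable graph of genus $g$ without legs. A vertex $v$ has genus $g(v)$ and valence $n(v)$, and $\chi(v)=2g(v)-2+n(v)$. Each vertex has a colour $i(v)\in\{1,\dots,N\}$, which its half-edges $f$ inherit, and each half-edge has an exponent $k(f)\ge0$. The brackets are integrals of $\psi$-classes over moduli spaces of stable curves.

For convergent and generically semisimple quantum cohomology, \eqref{eq:givental} equals the Gromov-Witten potential at the tame points of $\Delta$. This is Teleman's theorem \cite{Teleman}, in the analytic form of \cite{CI}.

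\subsection{The upper bound and the leading pole}
\begin{proposition}\label{prop:upper}
The function
\[
\Phi_g=\frac{(h_1\cdots h_N)^{5g-5}}{(2g)!}\,\mF_g
\]
is holomorphic on $\mU$. On each compact subset of $\mU$ we have $|\Phi_g|\le C^g$, with $C$ independent of $g\ge2$. On $\{h_1=0\}$,
\begin{equation}\label{eq:leading}
\Phi_g=\frac{a_g}{(2g)!}\,(-\partial_1h_1)^{3g-3}(h_2\cdots h_N)^{5g-5}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\Gamma$ have $p$ vertices and $e$ edges, so that $p\le2g-2$ and $e\le3g-3$. For dimension reasons, a nonzero term of \eqref{eq:givental} has $m\le3g(v)-3+n(v)$ at each vertex. Moreover
\[
\sum_v\chi(v)=2g-2,\qquad\sum_v\bigl(3g(v)-3+n(v)\bigr)=3g-3-e .
\]
Hence each term has degree at most $5g-5$ in the $h_i^{-1}$, and $\Phi_g$ is holomorphic. The power $h_1^{-(5g-5)}$ occurs only for the graph without edges, with colour $1$, $m=3g-3$ and all $l_j=2$. By \eqref{eq:dh} we have $T_2^1=(R_1h)_1=(R_1)_{11}h_1-\partial_1h_1$. This proves \eqref{eq:leading}.

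Fix a compact set. The constants $C_1,C_2,\dots$ below depend only on it. Equation \eqref{eq:R} determines the off-diagonal part of $R_{k+1}$, and its next instance gives $(k+1)(R_{k+1})_{ii}=-\sum_{j\ne i}V_{ij}(R_{k+1})_{ji}$. By induction $\|R_k\|\le C_1^kk!$, and therefore
\[
\|T_l\|\le C_2^l\,l!,\qquad\|W_{kl}\|\le C_2^{k+l+1}k!\,l! .
\]
Aggarwal \cite[Proposition 1.2]{Aggarwal} proved that
\[
\corr{\tau_{k_1}\cdots\tau_{k_n}}_g\le\Bigl(\frac32\Bigr)^{n-1}\frac{(6g-5+2n)!!}{24^g\,g!\,\prod_i(2k_i+1)!!}.
\]
It follows that $k_1!\cdots k_n!\corr{\tau_{k_1}\cdots\tau_{k_n}}_g\le C_3^{2g-2+n}(2g-2+n)!$.

At a vertex $v$, the numbers $n(v)$ and $m$ and the sum of all exponents are at most $3\chi(v)$. So there are at most $C_4^{\chi(v)}$ choices of the colour, of $m$ and of the exponents. Using $(\chi+m)!/m!\le2^{\chi+m}\chi!$, we obtain
\[
(2g)!\,|\Phi_g|\le C_5^g\sum_\Gamma\frac1{\sharp\Aut(\Gamma)}\prod_v\chi(v)! .
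\]
A graph arises from an ordered list of pairs $(g(v),n(v))$ by pairing up $2e$ half-edges. Thus the last sum is at most
\[
\sum_{\text{lists}}\frac{(2e-1)!!}{p!}\prod_v\frac{\chi(v)!}{n(v)!},
\]
and there are at most $C_6^g$ lists. Put $b=e-p+1=g-\sum_vg(v)$. Then
\[
\frac{(2e-1)!!}{p!}\le4^e\,b!,\qquad
\prod_v\frac{\chi(v)!}{n(v)!}\le\prod_v2^{2g(v)+n(v)}(2g(v))!\le4^{g+e}(2g-2b)! .
\]
Since $b!\,(2g-2b)!\le(2g)!$, the bound follows.
\end{proof}

\subsection{Fold points}
We call $u^*\in\mU$ a \emph{fold point} if exactly one of the $h_i$ vanishes at $u^*$, and $\partial_ih_i(u^*)\ne0$ for this $i$.

\begin{proposition}\label{prop:fold}
If $\mU$ contains a fold point, then the conclusions of Theorem \ref{thm:frob} hold.
\end{proposition}
\begin{proof}
Let $h_1(u^*)=0$. Set $b_1=1/12$, and $b_g=(5g-5)(5g-3)a_g$ for $g\ge2$. By the Witten-Kontsevich theorem, these numbers satisfy the Painlev\'e I recursion \cite{IZ}
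\[
b_g=\frac{(5g-6)(5g-4)}{12}\,b_{g-1}+\frac12\sum_{j=1}^{g-1}b_jb_{g-j}.
\]
All terms are positive, and the first one alone gives $a_g\ge c_1^g(2g)!$ for some $c_1>0$. By \eqref{eq:leading}, we get $|\Phi_g(u^*)|\ge c_2^g$ with $c_2>0$.

The functions $\varphi_g=g^{-1}\log|\Phi_g|$ are plurisubharmonic on the connected manifold $\mU$. They are locally uniformly bounded above, and they are bounded below at $u^*$. Let $\varphi$ be the limit superior of any subsequence. Its upper semicontinuous regularization $\varphi^*$ is plurisubharmonic and is not identically $-\infty$. Moreover $\varphi=\varphi^*$ outside a pluripolar set \cite{BT}. Hence $\{\varphi=-\infty\}$ is pluripolar.

Applied to the full sequence, this gives part (2), because the $h_i$ do not vanish on $M$. It also shows that $\sup_B\varphi_g$ cannot tend to $-\infty$ along a subsequence when $B$ is open and nonempty. No $\Phi_g$ is identically zero, so part (1) follows.

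For part (3), join $M$ to $u^*$ by a path in $\mU$ that meets $\{h_1\cdots h_N=0\}$ only at its end. The flat coordinates continue along it by $d\tau=\sum_ih_if_i\,du_i$, and the Jacobian of $u\mapsto\tau$ is $h_1\cdots h_N\det\Psi$. So this map is locally biholomorphic before the end of the path. At $u^*$ the kernel $\C\partial_1$ of its differential is transverse to the smooth critical set $\{h_1=0\}$. The map is therefore a fold, of the form $(y_1,\dots,y_N)\mapsto(y_1^2,y_2,\dots,y_N)$ in suitable coordinates.

After multiplying $y_1$ by a nonvanishing function of $y_2,\dots,y_N$, we may assume that $h_1^5/(-\partial_1h_1)^3=y_1^5(1+O(y_1))$. Put $\varrho=y_1^2$. Then \eqref{eq:leading} gives the expansion in part (3). Finally, the determinant of the trace form of $\star$ in a flat orthonormal basis is $(h_1\cdots h_N)^{-2}$, so the structure constants are unbounded near $u^*$.
\end{proof}

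\section{Stokes matrices and the existence of fold points}\label{sec:stokes}
In this section we prove Theorem \ref{thm:frob} by constructing a fold point. We assume the hypotheses of that theorem throughout.

\subsection{Monodromy data}\label{subsec:RH}
We recall the construction of $\mU$; see \cite{Dubrovin,Malgrange,Sabbah,GGI}. Parallel transport in $u$ identifies the restrictions of the $z$-connection to $\Proj^1\setminus\{0\}$. We regard them as one fixed bundle with a connection that is logarithmic at $\infty$. Its fibre at $\infty$ is $H$.

Consider a lift of the chamber $\re u_1<\dots<\re u_N$ to the universal cover. Let $\Pi_+$ and $\Pi_-$ be sectors slightly wider than the upper and lower half planes. The lift determines flat frames $Y_\pm$ on $\Pi_\pm$, which are asymptotic to the formal flat frame at points of $\mU$. They satisfy
\[
Y_+=Y_-S\ \text{ on }\R_{>0},\qquad Y_+=Y_-S^T\ \text{ on }\R_{<0},
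\]
where the Stokes matrix $S$ is upper triangular and unipotent. The monodromy in the frame $Y_+$ is $S^{-1}S^T$. Since $\mu$ has real eigenvalues,
\begin{equation}\label{eq:unimodular}
\text{all eigenvalues of $S^{-1}S^T$ have absolute value one.}
\end{equation}

Let $D_\pm(z)$ be invertible holomorphic matrices on $\Pi_\pm$. Suppose that $D_-SD_+^{-1}$ and $D_-S^TD_+^{-1}$ tend exponentially fast to the identity as $z\to0$, near $\R_{>0}$ and $\R_{<0}$ respectively. Declare a section $x=Y_\pm c_\pm(z)$ to be holomorphic at $0$ if $D_\pm c_\pm$ is bounded. By the Malgrange-Sibuya theorem, this defines a vector bundle $\mE(D)$ on $\Proj^1$, which depends holomorphically on parameters. The vectors $D_\pm c_\pm$ have a common asymptotic expansion $\hat x\in\C[\![z]\!]^N$, and $x\mapsto\hat x(0)$ identifies the fibre at $0$ with $\C^N$.

The isomonodromic family is $\mE_u=\mE(e^{U/z})$. It has degree zero, and $\mU$ is the locus where it is trivial. If $\one$ also denotes the global section with value $\one$ at $\infty$, then $h=\hat\one(0)$.

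Let $\alpha_1,\dots,\alpha_N$ be the members of the frame $Y_+$. Define a symmetric form by $(\alpha_i,\alpha_j)=G_{ij}$, where $G=S+S^T$. The reflections $r_i(v)=v-(v,\alpha_i)\alpha_i$ satisfy
\begin{equation}\label{eq:coxeter}
r_1\cdots r_N=-S^{-1}S^T .
\end{equation}
Allowing renumbering of the $u_i$, the lifts of the chamber are indexed by the braid group. Up to signs, its generators act on the frame by the \emph{mutations}
\[
(\alpha_i,\alpha_{i+1})\mapsto(r_i\alpha_{i+1},\alpha_i),\quad\text{with inverses}\quad(\alpha_i,\alpha_{i+1})\mapsto(\alpha_{i+1},r_{i+1}\alpha_i).
\]
The entries of the new Stokes matrix above the diagonal are the pairings of the new vectors. Mutations preserve indecomposability.

\subsection{A large Stokes multiplier}
\begin{lemma}\label{lem:mutation}
After a sequence of mutations, $S_{12}\notin[-2,2]$.
\end{lemma}
\begin{proof}
Inverse mutations move any subsequence of the frame to the front without changing it. So if the lemma fails, all pairings between members of any mutated frame lie in $[-2,2]$. In particular $G$ is real.

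Choose a minimal subsequence whose Gram matrix $G'$ is not positive semidefinite, and move it to the front as $\alpha_1,\dots,\alpha_m$. By minimality, $G'$ is nondegenerate of signature $(m-1,1)$. Consider $c'=r_1\cdots r_m$ on the real span of these vectors. By \eqref{eq:coxeter} for the subsequence, $\det(1-c')=\det G'\ne0$. Each $r_i$ fixes a vector of negative norm, so $c'$ preserves each of the two convex cones of vectors of nonpositive norm. By Brouwer's theorem, $c'$ has an eigenvector $v$ with eigenvalue $\lambda>0$, and necessarily $\lambda\ne1$.

If $(\alpha_j,v)=0$ for all $j>m$, then $r_1\cdots r_Nv=\lambda v$, which contradicts \eqref{eq:unimodular}. Thus for some $j>m$ the sequence $(\alpha_j,c'^kv)$, $k\in\Z$, is unbounded. So is $(\alpha_j,c'^k\alpha_i)$ for some $i\le m$.

On the other hand, mutating $\alpha_m$ to the front turns it into $-c'\alpha_m$ and preserves the product $c'$. Doing this $m$ times replaces each $\alpha_i$, $i\le m$, by $-c'\alpha_i$. Hence $\pm c'^k\alpha_i$ and $\alpha_j$ belong to a common mutated frame for every $k\in\Z$. This is a contradiction.
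\end{proof}

From now on we work over a lift of the chamber with $\kappa:=S_{12}\notin[-2,2]$. Choose $\sigma$ with $2\cos2\pi\sigma=2-\kappa^2$. Then $\sigma\notin\R$. The upper left $2\times2$ block $S_2$ of $S$ has monodromy eigenvalues $e^{\pm2\pi\iu\sigma}$, so \eqref{eq:unimodular} forces $N\ge3$. We keep the freedom to change $\sigma$ by an integer.

\subsection{Collision of two canonical coordinates}
We begin with a model of rank two. Apply the construction of \S\ref{subsec:RH} to the Stokes matrix $S_2$ and the exponents $(-\frac12,\frac12)$, with coordinate $\xi$ in place of $z$. This gives a bundle $\mB$ with connection on $\C$, irreducible because $\kappa\ne0$. Let $\beta_\pm$ be flat sections with monodromy $e^{\mp2\pi\iu\sigma}$. Extend $\mB$ over $\infty$ by the frame $(\xi^\sigma\beta_+,\xi^{-\sigma}\beta_-)$.

The extension has degree zero, and it is trivial. Indeed, the second fundamental form of a subbundle $\mO(k)$ with $k\ge1$ would be a section of $\mO(1-2k)$, so that subbundle would be invariant. Trivialize $\mB$ by its fibre at $0$. The connection becomes
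\[
\xi\partial_\xi+\xi^{-1}\diag(-\tfrac12,\tfrac12)+A,
\]
where $A$ has zero diagonal and eigenvalues $\pm\sigma$. Its two canonical flat frames have the form
\[
B_\pm(\xi)=P(1/\xi)\diag(\xi^{-\sigma},\xi^\sigma)\,K_\pm .
\]
The constant matrices $K_\pm$ express these frames in terms of $(\beta_+,\beta_-)$, so they do not change when $\sigma$ changes by an integer. Both $P$ and $P^{-1}$ are entire and of at most exponential growth. The columns of $P(0)$ are eigenvectors of $A$ with nonzero eigenvalues. Since $A$ has zero diagonal,
\begin{equation}\label{eq:P}
\text{all four entries of $P(0)$ are nonzero.}
\end{equation}

Now write $u_1=u_0-t/2$ and $u_2=u_0+t/2$. Let $u'=(u_0,u_3,\dots,u_N)$ vary in a small ball $B'$ on which $\re u_0<\re u_3<\dots<\re u_N$. For $w\in\C^\times$ and small $t\in\C$, including $t=0$, define block diagonal matrices
\[
D_\pm=\diag\Bigl(e^{u_0/z}P(t/z)\diag(wz^{-\sigma},w^{-1}z^\sigma)K_\pm,\ e^{u_3/z},\dots,e^{u_N/z}\Bigr).
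\]
The relations between $B_+$ and $B_-$ show that the diagonal blocks of $D_-SD_+^{-1}$ and $D_-S^TD_+^{-1}$ are identity matrices. The other blocks decay exponentially when $t$ is small, by the growth bound on $P^{\pm1}$. We thus obtain a holomorphic family of bundles $\mE_{t,w,u'}=\mE(D)$.

For $t>0$ and $w=t^\sigma$, the first block is $e^{u_0/z}B_\pm(z/t)$, so $D_\pm e^{-U/z}\to1$. Hence
\begin{equation}\label{eq:family}
\mE_u=\mE_{t,t^\sigma,u'},
\end{equation}
compatibly with the framings at $0$ and $\infty$. Both sides are isomonodromic families, so this identity persists under analytic continuation in $\log t$.

At $t=0$ the bundle does not depend on $w$, apart from its framing. It is $\mE^0=\mE(D^0)$, where
\[
D^0_\pm=\diag\Bigl(e^{u_0/z}\diag(z^{-\sigma},z^\sigma)K_\pm,\ e^{u_3/z},\dots,e^{u_N/z}\Bigr).
\]
It has degree zero. We index the formal components of its sections by $+,-,3,\dots,N$. Let $\pi_0$ be the projection to the components $\pm$, and let $\pi_j$ be the projection to the $j$th component. For $a\in\{0,3,\dots,N\}$, the connection acts on $\hat x$ by
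\begin{equation}\label{eq:formal}
\nabla_a=\frac{\partial}{\partial u_a}-\frac{\pi_a}z,\qquad
\nabla_{z\partial_z}=z\partial_z+\frac1z\sum_au_a\pi_a+\diag(\sigma,-\sigma,0,\dots,0).
\end{equation}
The operators $\nabla_a$ are regular at $z=\infty$.

\begin{lemma}\label{lem:irreducible}
The meromorphic connection on $\mE^0_{u'}$ is irreducible. Consequently, every formal component of a nonzero rational section is a nonzero series.
\end{lemma}
\begin{proof}
The rank one summands in \eqref{eq:formal} are pairwise non-isomorphic, since $2\sigma\notin\Z$. So the formal completion of a subconnection is the sum of the summands indexed by a subset $I$. Its monodromy has the same determinant as its formal monodromy. By \eqref{eq:unimodular} and $\sigma\notin\R$, the set $I$ contains both or neither of the indices $\pm$.

The sectors $\Pi_\pm$ have opening greater than $\pi$, so formal solutions lift to them uniquely. The subconnection is therefore spanned by the members of $Y_+$ indexed by $I$, where $\{+,-\}$ is read as $\{1,2\}$. It is also spanned by the corresponding members of $Y_-$. Thus both $S$ and $S^T$ preserve $\C^I$. As $S$ is indecomposable, $I$ is empty or is everything.

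If a formal component of a section vanishes, the same component vanishes on the subconnection generated by that section. This gives the second assertion.
\end{proof}

\begin{lemma}\label{lem:trivial}
After replacing $\sigma$ by $\sigma+1$ or $\sigma-1$ if necessary, $\mE^0_{u'}$ is trivial for generic $u'\in B'$.
\end{lemma}
\begin{proof}
Shrink $B'$ so that the splitting type is constant, and suppose that it is not trivial. Let $m\ge1$ be the largest degree of a summand, and let $-m'\le-1$ be the smallest.

Let $x$ be a nonzero section of $\mE^0(-m\infty)$ over $\Proj^1\times B'$. If $\pi_a\hat x(0)\equiv0$, then $\nabla_ax$ is again such a section. By \eqref{eq:formal}, passing from $x$ to $\nabla_ax$ lowers the order of vanishing of $\pi_a\hat x$ by one. This order is finite by Lemma \ref{lem:irreducible}. So for each $a$ there is a section with $\pi_a\hat x(0)\not\equiv0$, and a generic linear combination $x$ has this property for all $a$.

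The $N-1$ sections $z\nabla_ax$ of $\mE^0((1-m)\infty)$ have the values $-\pi_a\hat x(0)$ at $0$, which are independent for generic $u'$. Thus at least $N-1$ summands have degree $\ge m-1$. By the same argument for the dual bundle, at least $N-1$ summands have degree $\le1-m'$. Since $N\ge3$, some summand satisfies both conditions. Hence $m=m'=1$, and the splitting type is $\mO(1)\oplus\mO^{N-2}\oplus\mO(-1)$.

Let $x$ and $y$ generate the sections of $\mE^0(-\infty)$ and $(\mE^0)^\vee(-\infty)$. Write $x_\pm$ and $y_\pm$ for their components at $z=0$. We have just seen that $(x_+,x_-)$ and $(y_+,y_-)$ are nonzero for generic $u'$. The function $\langle y,\nabla_0x\rangle$ has at most a simple pole at $0$ and a double zero at $\infty$, so it vanishes. Its residue gives $x_+y_++x_-y_-=0$. It follows that $x_+y_-\ne0$ or $x_-y_+\ne0$.

Suppose that $x_+y_-\ne0$. The bundle defined with $\sigma+1$ consists of the sections $x'$ whose component $+$ vanishes at $0$ and whose component $-$ has at most a simple pole, the other components being regular. Let $x'$ be a global section of it that vanishes at $\infty$. As before $\langle y,x'\rangle=0$, and $y_-\ne0$ shows that $x'$ has no pole. So $x'$ is a multiple of $x$, and $x_+\ne0$ forces $x'=0$. A bundle of degree zero on $\Proj^1$ with no nonzero section vanishing at $\infty$ is trivial. If instead $x_-y_+\ne0$, the same argument applies to $\sigma-1$.
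\end{proof}

Choose $\sigma$ as in Lemma \ref{lem:trivial}, and shrink $B'$ so that $\mE^0_{u'}$ is always trivial. Let $h^0=(h^0_+,h^0_-,h^0_3,\dots,h^0_N)$ be the value at $0$ of the global section $\one$.

\begin{lemma}\label{lem:unit}
No component of $h^0$ vanishes identically on $B'$.
\end{lemma}
\begin{proof}
Suppose that $h^0_j\equiv0$ for some $j\ge3$. Then $\nabla_j\one$ is holomorphic on $\Proj^1$ and vanishes at $\infty$, so it is zero. The $j$th formal component $\phi$ of $\one$ then satisfies $z\,\partial\phi/\partial u_j=\phi$. This forces $\phi=0$, contrary to Lemma \ref{lem:irreducible}.

Next trivialize $\mE^0$ by its fibre at $0$. The $z$-connection becomes $z\partial_z+z^{-1}\sum u_a\pi_a+V^0$, where the upper left block of $V^0$ is $\diag(\sigma,-\sigma)$. As in \eqref{eq:dh},
\[
\frac{\partial h^0_\pm}{\partial u_j}=\frac{V^0_{\pm,j}}{u_j-u_0}\,h^0_j\qquad(j\ge3).
\]
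If $h^0_+\equiv0$, then the row $+$ of $V^0$ vanishes off the diagonal. The constant hyperplane on which the coordinate $+$ vanishes is then a subconnection, again contrary to Lemma \ref{lem:irreducible}. The same argument applies to $h^0_-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:frob}}
Fix $u'\in B'$ at which all components of $h^0$ are nonzero. Triviality is an open condition, so $\mE_{t,w,u'}$ is trivial for small $t$, locally uniformly in $w$ and $u'$. The value $\tilde h(t,w,u')$ at $0$ of its section $\one$ is holomorphic there. At $t=0$ we have
\[
\begin{pmatrix}\tilde h_1\\ \tilde h_2\end{pmatrix}=P(0)\begin{pmatrix}w\,h^0_+\\ w^{-1}h^0_-\end{pmatrix},\qquad\tilde h_j=h^0_j\quad(j\ge3).
\]
By \eqref{eq:P}, $\tilde h_1(0,w,u')$ is a combination of $w$ and $w^{-1}$ with two nonzero coefficients. It therefore has a simple zero $w_0\in\C^\times$. Since $P(0)$ is invertible, all the other components are nonzero at $w_0$.

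The solutions of $e^{\sigma\ell}=w_0$ form a coset of $2\pi\iu\,\sigma^{-1}\Z$. Because $\sigma\notin\R$, there is a sequence $\ell_k$ of solutions with $\re\ell_k\to-\infty$. Put $\log t=\ell_k+\nu$. By \eqref{eq:family},
\[
h(u)=\tilde h(e^{\ell_k+\nu},w_0e^{\sigma\nu},u')\longrightarrow\tilde h(0,w_0e^{\sigma\nu},u')\qquad(k\to\infty),
\]
uniformly for small $\nu$. By Hurwitz's theorem, for large $k$ the function $h_1$ has a zero $\nu_k$, with $\nu_k\to0$. This zero lies in $\mU$, and the other $h_i$ do not vanish at it.

At these zeros $t\,\partial h_1/\partial t$ tends to a nonzero limit, while $\partial h_1/\partial u_0$ stays bounded and $t\to0$. Since $\partial_1=\frac12\partial/\partial u_0-\partial/\partial t$, we get $\partial_1h_1\ne0$ for large $k$. These points are fold points, and Proposition \ref{prop:fold} completes the proof. \qed

\section{Quantum cohomology and proof of Theorem \ref{thm:main}}\label{sec:qh}
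In this section we check the hypotheses of Theorem \ref{thm:frob} for quantum cohomology. The main input is the hard Lefschetz theorem. We need no description of the Stokes matrix by exceptional collections.

\subsection{The Stokes matrix of quantum cohomology}
Let $\Delta^\circ\subset\Delta$ be the locus where all the $e^{\tau^a}$, $a\le r$, are nonzero and $E\star$ has distinct eigenvalues. It is the complement of a hypersurface. The operator $\mu$ acts on $H^{2k}(X)$ by $k-s/2$, so its eigenvalues are real.

\begin{lemma}\label{lem:qh}
Let $X$ be as in Theorem \ref{thm:main}. At each point of $\Delta^\circ$, the Stokes matrix $S$ is indecomposable and $G=S+S^T$ is not a real positive semidefinite matrix.
\end{lemma}
\begin{proof}
Both properties are invariant under mutation, so we may assume that the $\re u_i$ are distinct. We identify $H$ with the space of flat sections through the standard fundamental solution $L(\tau,z)z^{-\mu}z^{-c_1}$, where $c_1=c_1(X)$ and $L(\tau,\infty)=1$; see \cite{GGI}. The monodromy in $z$ is $(-1)^se^{-2\pi\iu c_1}$.

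Put $\omega=\gamma_1$. The $z$-connections at $\tau$ and at $\tau+2\pi\iu\omega$ are equal. By the divisor equation, if the frame $Y_+$ at $\tau$ is the basis $(\alpha_i)$ of $H$, then at $\tau+2\pi\iu\omega$ it is $(e^{-2\pi\iu\omega}\alpha_i)$. These two points are joined by a path over $\Delta^\circ$. Hence the second basis is obtained from the first by mutations and signs, and it has the same Gram matrix.

For each connected component $I$ of the graph of $S$, let $H_I$ be the span of the $\alpha_i$ with $i\in I$. These subspaces are invariant under the monodromy, and mutations do not change the collection of them. So the unipotent operator $e^{-2\pi\iu\omega}$ permutes them. Some power of it preserves each $H_I$, and therefore so does $\omega$.

By hard Lefschetz, the filtration $H^{\ge2k}(X)$ is the weight filtration of the nilpotent operator $\omega$. It is thus the direct sum of the weight filtrations of the $H_I$. In particular the degrees occurring in $\gr H_I$ are symmetric about the middle, so $\mu$ has trace zero on $\gr H_I$.

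The subbundle of $H\times\Proj^1$ spanned by the flat sections in $H_I$ has fibre $\gr H_I$ at $\infty$. Its fibre at $0$ is the span of the $f_i$ with $i\in I$, and its formal exponents there are zero. By the residue theorem it has degree zero, so it is a constant subbundle. Hence $\mu$ preserves the span of the $f_i$ with $i\in I$. Each of the nonzero vectors $\sum_{i\in I}h_if_i$ is then an eigenvector of $\mu$ with eigenvalue $-s/2$. This eigenspace is $H^0(X)$, so there is only one component $I$.

Now suppose that $G$ is real and positive semidefinite. Mutations preserve the real span of the $\alpha_i$, so $e^{-2\pi\iu\omega}$ is an isometry of this real span. A unipotent isometry of a Euclidean space is trivial. Thus $\omega\cup H$ lies in the radical of $G$, which is
\[
\ker(1+S^{-1}S^T)=\ker\bigl(1+(-1)^se^{-2\pi\iu c_1}\bigr).
\]
If $s$ is even, this kernel is zero, which contradicts $\omega\ne0$. If $s$ is odd, it is the kernel of $c_1\cup$, so $c_1\cup\omega=0$. As $s\ge3$, hard Lefschetz gives $c_1=0$. Then $G=0$, which contradicts $G_{ii}=2$.
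\end{proof}

\subsection{GKM manifolds}
The quantum cohomology of an algebraic GKM manifold converges by \cite[Theorem 1.1]{Iritani:conv}. Its generic semisimplicity is stated there as an expectation, and was proved for $G/P$ in \cite{LLYZ}. We supply the argument needed here. It treats the logarithm of the Seidel element as a momentum conjugate to the equivariant parameter, a point of view taken from \cite{Teleman:ICM,Iritani:shift}.

\begin{lemma}\label{lem:ss}
If a torus acts on a smooth projective variety $X$ with isolated fixed points, then the big quantum cohomology of $X$ is generically semisimple.
\end{lemma}
\begin{proof}
Restrict the action to a subgroup $\C^\times$ with the same fixed points, and let $\lambda$ be the equivariant parameter. Lift the $\gamma_a$ to equivariant classes. Let $C_a(\lambda,\tau)$ be the matrix of equivariant quantum multiplication by $\gamma_a$. We work over $\Lambda=\mathbb K[\![\lambda,\tau]\!]$, where $\mathbb K$ is an algebraic closure of the fraction field of the Novikov ring.

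By localization, the discriminant $\delta=\det(\operatorname{tr}C_aC_b)$ is nonzero, even when the Novikov variables are set to zero. We must show that $\delta|_{\lambda=0}\ne0$. Let $\chi_1,\dots,\chi_N$ be the characters of the algebra over an algebraic closure of $\operatorname{Frac}\Lambda$. The one-forms $\theta_i=\sum_a\chi_i(\gamma_a)\,d\tau^a$ are closed in $\tau$, since $\partial C_b/\partial\tau^a=\partial C_a/\partial\tau^b$.

By \cite[\S3]{Iritani:shift}, there is a shift operator $(A_0+zA_1+\cdots)e^{-z\partial_\lambda}$ that commutes with every $z\,\partial/\partial\tau^a+C_a$. Its leading term $A_0$ is multiplication by the Seidel element $\mathsf S$, which is invertible over $\Lambda$. The coefficient of $z$ in the commutation relation is
\[
\frac{\partial A_0}{\partial\tau^a}+[C_a,A_1]+A_0\frac{\partial C_a}{\partial\lambda}=0 .
\]
Its diagonal entries in the idempotent basis give $\partial_\lambda\theta_i=-d\log\chi_i(\mathsf S)$.

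The algebra is a product of complete local $\Lambda$-algebras. In each factor we can write $\mathsf S=c(1+m)$, with $c\in\mathbb K^\times$ and $m$ in the maximal ideal. The series $\log(1+m)$ in the various factors define an element $\Xi$, which we view as a vector field in $\tau$ with coefficients in $\Lambda$. Then $d\chi_i(\Xi)=d\log\chi_i(\mathsf S)$. Indeed, the chain rule holds for polynomials in $m$, and it passes to the limit because it can be written as an identity between traces.

Cartan's formula now gives $(\partial_\lambda+\mathcal L_\Xi)\theta_i=0$. Since
\[
(\theta_1\wedge\dots\wedge\theta_N)^{\otimes2}=\delta\,(d\tau^1\wedge\dots\wedge d\tau^N)^{\otimes2},
\]
we obtain
\[
\partial_\lambda\delta+\Xi(\delta)+2(\operatorname{div}\Xi)\,\delta=0 .
\]
If $\delta$ vanished to order exactly $k\ge1$ in $\lambda$, the left-hand side would vanish to order exactly $k-1$. Hence $\delta|_{\lambda=0}\ne0$.
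\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:borel}}
Algebraic GKM manifolds satisfy the hypotheses by Lemma \ref{lem:ss} and \cite{Iritani:conv}. By Lemma \ref{lem:qh}, Theorem \ref{thm:frob} applies near every point of $\Delta^\circ$. The set $\Delta\setminus\Delta^\circ$ is nowhere dense and pluripolar. So we obtain parts (2) and (3), and the lower bound in part (1).

The upper bound holds locally uniformly on $\Delta^\circ$. Every point of $\Delta$ is the centre of a small disc whose boundary lies in $\Delta^\circ$. The maximum principle on nearby parallel discs extends the bound to a neighbourhood of that point. This proves part (1).

For part (4), let $c_{g,J}$, $J\in\Z_{\ge0}^N$, be the Taylor coefficients of $\mF_g$. Choose $0<\rho\le1/2$ such that $\Delta$ contains the closed polydisc of radius $4\rho$. Part (1) and Cauchy's inequalities give
\[
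\sum_J|c_{g,J}|\,\rho^{|J|}\ge c^g(2g)!,\qquad|c_{g,J}|\,(4\rho)^{|J|}\le C^g(2g)! .
\]
Since $\sum_J2^{-|J|}=2^N$, some $J$ satisfies $|c_{g,J}|(2\rho)^{|J|}\ge2^{-N}c^g(2g)!$. For this $J$ we have $2^{|J|}\le2^N(C/c)^g$, so $|J|=O(g)$.

The coefficient $c_{g,J}$ is a primary invariant with $n=J_{r+1}+\dots+J_N$ insertions and $n+|d|=|J|$, divided by $J_{r+1}!\cdots J_N!$. This product of factorials is at least $n!/N^n$. Part (4) follows after changing $c$ and $C$.

Finally we prove Corollary \ref{cor:borel}. By the dimension constraint, $E\mF_g=(g-1)(s-3)\mF_g$ for $g\ge2$. The flow of $\iu E$ rotates the coordinates of $\Delta$, and so preserves $\Delta$. When $s\ne3$, it rotates the variable $\zeta$ of the Borel transform through every angle, up to a nonzero overall factor. At a point where part (2) holds, the Borel transform has a finite radius of convergence, and hence a singularity on its circle of convergence. The flow moves this singularity onto any prescribed ray. \qed

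\end{document}
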